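# The Round Complexity of PCA in Quantum Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** The leading eigenvector of a matrix stored across a network is usually computed by repeated matrix-vector multiplication. For an $n\times n$ matrix with spectral gap $\gamma$, split between two sites at distance $\Delta$, Chebyshev iteration takes $O(\Delta\gamma^{-1/2}\log n)$ rounds. We prove that this is optimal among all protocols that send at most $n^{2-a}$ qubits, for any fixed $a\in(0,1)$ and all $n^{-a/4}\le\gamma\le 1/3000$. Messages and local computations are arbitrary, and the network may share unlimited entanglement.

We also determine the optimal error for computing $f(M)b$, for every continuous $f$. With $d$ exchanges and $o(n^2)$ qubits, it is asymptotically the error of the best polynomial of degree $d$. Both results follow from a quadratic lower bound for quantum pointer chasing on the orthogonal group.

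## 1 Introduction and overview

Suppose that the rows of a symmetric matrix $M\in\mathbb R^{n\times n}$ are stored at different nodes of a network, and that the nodes must compute its leading eigenvector $u$. Korada, Montanari and Oh [14] studied this problem under severe communication constraints. Their algorithm, Gossip PCA, multiplies a vector by independent sparsifications of $M$ and averages the iterates. It saves bandwidth in each round by using more rounds.

Two simple methods mark the ends of this tradeoff. The first collects $M$ at one node, which takes one trip across the network and about $n^2$ numbers. The second is the power method with Chebyshev or Lanczos acceleration [15]. It sends $n$ numbers per trip, but needs about $\gamma^{-1/2}\log n$ trips when the relative spectral gap is $\gamma$.

It is natural to ask whether an intermediate budget, say $n^{1.9}$, can substantially reduce the number of trips. Lower bounds for matrix-vector queries do not answer this question, because a node can send a sparsification, a preconditioner, or any nonlinear function of its data. A quantum network offers further options. A vector, or even a whole matrix, can be placed in the amplitudes of $O(\log n)$ qubits, and this gives exponential savings for some linear algebra tasks [9, 20].

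In this paper we show that none of these options helps in the worst case. If the two halves of $M$ are stored at distance $\Delta$, and each half sends at most $Q$ qubits, then a constant overlap with $u$ requires

$$t\;\ge\;\frac{c\,\Delta}{\sqrt\gamma}\,\log\frac{\gamma^3n^2}{Q}\tag{1}$$

rounds, whenever $Q\ge n$ and the argument of the logarithm exceeds an absolute constant.

The main step concerns a product $U_L\cdots U_1e_1$ of $m\times m$ orthogonal matrices held alternately by two parties. We show that computing it with fewer than $L$ exchanges takes $\Omega(m^2/(L^2\log 2L))$ qubits. The bounds obtained from ordinary pointer chasing are linear in $m$, and so say nothing about protocols that can afford to send a vector.

Section 2 defines the model and states the main theorem. Section 3 gives applications, and Section 4 discusses earlier work. Section 5 proves the main theorem using lemmas that are established in Section 6. Section 7 treats general matrix functions and linear systems.

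## 2 Main results

Logarithms are natural, and $X^*$ is the adjoint of $X$. We write $X\preceq Y$ when $Y-X$ is positive semidefinite.

### 2.1 Model

A network is a finite graph whose vertices we call *sites*. Each site has a quantum memory of arbitrary finite dimension. The memories start in an arbitrary joint state that does not depend on the input. In each round, every site performs a local operation and then sends registers to its neighbors. The sizes of these registers are fixed in advance.

Two sites $A$ and $B$, at graph distance $\Delta\ge1$, hold the input. Their operations may depend on their own inputs in any measurable way. A *$(t,Q)$-protocol* runs for $t$ rounds, during which each of $A$ and $B$ sends at most $Q\ge1$ qubits in total. Communication by other sites is free. At the end, $A$ and $B$ produce classical outputs by local measurements. Classical protocols with shared random bits are a special case.

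In the eigenvector problem, $n$ is even, $A$ holds the first $n/2$ rows of $M$, and $B$ holds the others. The output is a vector $\hat u\in\mathbb R^n$. Either each site outputs its own half, or one designated site outputs all of it. For a unit leading eigenvector $u$, put

$$\operatorname{ov}(\hat u,u)=\frac{\langle\hat u,u\rangle^2}{\|\hat u\|^2},\qquad \operatorname{ov}(0,u)=0 .$$

Let $\mathcal M(n,\gamma)$ be the set of real symmetric matrices with eigenvalues $\lambda_1=1$ and $\lambda_2,\dots,\lambda_n\in[0,1-\gamma]$. The protocol knows $n$ and $\gamma$.

### 2.2 Analysis

**Theorem 2.1.** *There are absolute constants $c,Z_0>0$ with the following property. Let $0<\gamma\le1/3000$ and $Q\ge n$, and assume that $Z\equiv\gamma^3n^2/Q\ge Z_0$. For every $(t,Q)$-protocol with*

$$t\le c\,\Delta\,\gamma^{-1/2}\log Z,$$

*there is a matrix $M\in\mathcal M(n,\gamma)$ on which $\mathbb E\operatorname{ov}(\hat u,u)\le Z^{-1/4}$.*

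Thus a protocol that stops early can produce a vector almost orthogonal to $u$, even though it knows the leading eigenvalue. The matching upper bound is standard.

**Remark 2.2.** *For $1/n\le\gamma\le1/2$, there is a classical protocol with $t=O(\Delta\gamma^{-1/2}\log n)$ and $Q=O(n\gamma^{-1/2}\log^2n)$ that achieves $\mathbb E\operatorname{ov}(\hat u,u)\ge1-1/n$ on every $M\in\mathcal M(n,\gamma)$.*

## 3 Examples and applications

### 3.1 Round-communication tradeoff

Fix $a\in(0,1)$, and let $n^{-a/4}\le\gamma\le1/3000$. If $Q\le n^{2-a}$, then $Z\ge n^{a/4}$. For every budget between that of Remark 2.2 and $n^{2-a}$, the optimal number of rounds is therefore

$$\Theta_a\big(\Delta\,\gamma^{-1/2}\log n\big),$$

for classical and quantum protocols alike. The exponent $2$ cannot be raised, because $O(n^2\log n)$ bits suffice to exchange the inputs to adequate precision in $\Delta$ rounds.

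### 3.2 Comparison with Gossip PCA

In the setting of [14], there are $n$ nodes on a complete graph, each holding one row. Suppose that each node sends at most $\chi\ge1$ bits or qubits in total, with a classical broadcast counted once. Merging each half of the nodes into one site gives $\Delta=1$ and $Q\le n\chi$. Constant overlap then requires

$$t\ge c\,\gamma^{-1/2}\log(\gamma^3n/\chi)$$

whenever $\gamma^3n/\chi\ge Z_0$, after enlarging $Z_0$ according to the desired overlap. When nodes can broadcast, the protocol of Remark 2.2 runs with $O(\log n)$ bits per node per round.

The sampling guarantees behind [14] apply to matrices with entries of order $\|M\|/n$. Our hard matrices are outside that class, and Theorem 2.1 makes no claim about it.

### 3.3 Extensions

*Quantum streaming.* Consider an algorithm with $S$ qubits of memory that makes $p$ passes over the rows of $M$ and then outputs $\hat u$. Passing its memory back and forth gives a $(2p,pS)$-protocol with $\Delta=1$. Let $S\le n^{2-a}$, with $\gamma$ as in Section 3.1. Either $p\ge n^{a/6}$, or Theorem 2.1 applies with $Q=n^{2-5a/6}$ and $Z\ge n^{a/12}$. In both cases, constant overlap requires $p=\Omega_a(\gamma^{-1/2}\log n)$.

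*Questions left open.* We have not optimized the factor $\gamma^3$ in (1). We do not determine the quantum communication cost when the number of rounds is unlimited. Our proof also uses the fact that the output is a classical vector, so it does not cover estimation of the eigenvalue alone.

## 4 Related Work

Decentralized power iteration was analyzed by Kempe and McSherry [11], and its sparsified version in [14]. Simchowitz, El Alaoui and Recht [24] proved a lower bound of order $\gamma^{-1/2}\log n$ for classical algorithms that access $M$ through matrix-vector products. Query bounds for linear systems appear in [7], and related quantum query bounds in [2, 5]. These results restrict access to the data, whereas a site in our model knows its half completely.

Round lower bounds for distributed optimization were proved by Arjevani and Shamir [1] and, on networks, by Scaman et al. [23]. Their multi-round bounds restrict the iterates to spans generated by specified local operations. Bounds on the total number of bits for distributed regression can be found in [8].

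The closest results for unrestricted protocols concern pointer chasing, both classical [22] and quantum [13, 10]. Gilboa, Michaeli, Soudry and McClean [9] consider a product of $L$ alternately held unitaries of dimension $m$. For the easier task of estimating one observable, they show that either $\Omega(L)$ rounds or $\Omega(m/L^4)$ qubits are needed. Reductions from ordinary pointer chasing cannot reach quadratic communication, because a map on $m$ points has only $O(m\log m)$ bits. Montanaro and Shao [20] study the quantum communication needed to prepare a state proportional to the solution of a regression problem.

Several ingredients of our proof are borrowed. Purifying the inputs and inserting a pointer by a local operation is the method of [13, 10]. Lemma 6.1 is the smoothing construction of Datta and Renner [6]. Klartag and Regev [12] used spherical harmonics in a related classical communication problem. Our hard matrices are connection Laplacians [25], and the use of large girth goes back to Linial [16]. The passage from best approximation to tridiagonal matrices in Section 7 follows Montanaro and Shao [21].

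The new steps are Lemmas 5.2 and 6.2, which tolerate a large leak of information about every pointer, and the reduction in Section 5.2.

## 5 Proof of the Main Theorem

In ordinary pointer chasing, one shows that a player's state is almost independent of the next pointer. This fails when the pointers are vectors. A message of $m^{1.9}$ bits can describe many rows of a matrix $U$, and thereby many coordinates of $Ux$ for every $x$.

We use a weaker notion of ignorance. A site counts as ignorant of a pointer if the dependence of the global state on that pointer can be created by an operator acting elsewhere. The operator need not be unitary, and its norm may be as large as $e^{o(m)}$. We show that passing from one pointer to the next adds only about $\sqrt Q$ to the logarithm of this norm. Because the loss is additive, the argument survives polynomially many steps.

### 5.1 Products of random orthogonal matrices

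Let $m\ge3$, and let $U_1,\dots,U_L$ be independent Haar matrices in $O(m)$. They are held alternately by $A$ and $B$, starting with either site. Write $O_j$ for the site that holds $U_j$, and set $w=U_L\cdots U_1e_1$.

**Theorem 5.1.** *Consider a $(t,Q)$-protocol with $t<L\Delta$, in which the input site other than $O_L$ outputs a unit vector $z\in\mathbb R^m$. Then*

$$\mathbb E\langle z,w\rangle^2\;\le\;\delta(L,Q,m)\equiv\frac{40L\big(\sqrt{Q\log2L}+\log m\big)}{m}.$$

We first define the pointers. The Poisson kernel of the sphere $S^{m-1}$, relative to the uniform probability measure, is

$$p_s(x,y)=\frac{1-s^2}{\|y-sx\|^m},\qquad0<s<1 .$$

It is a symmetric, rotation invariant Markov kernel, and it multiplies spherical harmonics of degree $i$ by $s^i$ [3, Chapter 5]. In particular, the composition of $p_s$ and $p_{s'}$ is $p_{ss'}$. We fix

$$s^2=1-\frac1{2L},\qquad H=\exp\big(2\sqrt{Q\log2L}\,\big).$$

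By enlarging the memories, we may assume that the initial state is pure and that all operations before the final measurement are unitary. Let $\mathcal H$ be the Hilbert space of all memories. At any given moment, the protocol has a state $\psi(U_1,\dots,U_L)\in\mathcal H$. We regard this function of the inputs as a unit vector

$$\Psi_0\in L^2(O(m))^{\otimes L}\otimes\mathcal H,$$

and treat the $j$-th factor $L^2(O(m))$ as a register that stays at $O_j$. The operation of each site is then a unitary acting on that site's registers.

Put $x_0=e_1$, and let $x_1,\dots,x_L$ be independent uniform points of the sphere. Let $N_j$ be multiplication by $\sqrt{p_s(U_jx_{j-1},x_j)}$, and define

$$\Psi_j=N_j\cdots N_1\Psi_0 .$$

The vector $\Psi_j$ depends on $x_1,\dots,x_j$. It has norm one, because $\mathbb E_U\,p_s(Ux,y)=1$ for all $x,y$. Moreover,

$$\mathbb E_{x_j}N_j^2=I.\tag{2}$$

Each $N_j$ commutes with every operation of the protocol, so all the $\Psi_j$ evolve under the same unitaries. For a vector $\Phi$ depending on the pointers, write $\|\Phi\|_{\rm av}=(\mathbb E_x\|\Phi\|^2)^{1/2}$.

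We say that pointer $j$ is *$(\Gamma,\varepsilon)$-confined* to a set of registers if there are operators $K=K(x_1,\dots,x_j)$, acting only on those registers, such that

$$\|K\|^2\le\Gamma,\qquad\|\Psi_j-K\Psi_{j-1}\|_{\rm av}\le\varepsilon .$$

**Lemma 5.2.** *Fix a moment of the protocol and an index $1\le j<L$. Let $\mathcal S$ be the registers currently at $O_{j+1}$. Let $\mathcal R$ be all other registers, including those in transit. Suppose that pointer $j$ is $(\Gamma,\varepsilon)$-confined to $\mathcal R$, with $\varepsilon\le1$. Then, for every $\eta>0$, pointer $j+1$ is $(\Gamma H\eta^{-4},\varepsilon+3\eta)$-confined to $\mathcal S$.*

The lemma is proved in Section 6.2.

*Proof of Theorem 5.1.* We may assume $L\le m$, since otherwise $\delta\ge1$. By adding idle rounds, we may also assume $t=L\Delta-1$. Put

$$\eta=\frac1{3L\sqrt m},\qquad\Gamma_j=(H\eta^{-4})^{j-1},\qquad\varepsilon_j=3(j-1)\eta\le m^{-1/2}.$$

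We claim that after round $(j-1)\Delta$, pointer $j$ is $(\Gamma_j,\varepsilon_j)$-confined to the registers of $O_j$.

Initially, the register of $U_1$ contains the constant function $1$ and is in a product state with the rest. A rank-one operator of norm one maps this function to $\sqrt{p_s(U_1e_1,x_1)}$. This proves the claim for $j=1$.

Assume the claim for $j$. When the protocol applies a unitary $W$, replacing $K$ by $WKW^*$ preserves both confinement bounds. Each round enlarges the set of sites on which $K$ acts by at most one step in the network. Hence, after round $j\Delta-1$, the operator $K$ still acts trivially at the other input site.

Suppose that $j<L$. In round $j\Delta$, let $O_{j+1}$ perform its operation and emit its messages before the other sites act. This ordering does not change the outcome of the round. At this intermediate moment, Lemma 5.2 confines pointer $j+1$ to the registers retained by $O_{j+1}$. The remainder of the round does not touch those registers, so the claim follows for $j+1$.

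In particular, at time $t$ pointer $L$ is $(\Gamma_L,m^{-1/2})$-confined to registers outside the output site.

Now consider the following experiment. Draw the Haar inputs and run the protocol. Conditionally on the inputs, and independently of the run, generate a Markov chain $X_0=e_1,X_1,\dots,X_L$ with transition densities $p_s(U_jX_{j-1},\cdot)$.

Let $a=2\log(m\Gamma_L)/m$. Let $T(x)$ be the measurement operator, at the output site, of the event $\langle z,x\rangle^2>a$. It satisfies $0\preceq T(x)\preceq I$. For fixed $z$, a uniform $x$ satisfies this event with probability at most $2e^{-ma/2}$ [4, Lemma 2.2]. Hence $\mathbb E_xT(x)\preceq2e^{-ma/2}I$.

The operator $K$ commutes with $T(x_L)$, and $\Psi_{L-1}$ does not depend on $x_L$. Therefore

$$\begin{aligned}
\mathbb P\{\langle z,X_L\rangle^2>a\}&=\|T(x_L)^{1/2}\Psi_L\|_{\rm av}^2\\
&\le\frac2m+2\Gamma_L\|T(x_L)^{1/2}\Psi_{L-1}\|_{\rm av}^2
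\le\frac2m+4\Gamma_Le^{-ma/2}=\frac6m .
\end{aligned}$$

It follows that $\mathbb E\langle z,X_L\rangle^2\le a+6/m$.

Given the inputs and $z$, the density of $X_L$ is $p_{s^L}(w,\cdot)$. The function $\langle z,\cdot\rangle^2-1/m$ is a spherical harmonic of degree two, and $s^{2L}\ge1/2$. Thus

$$\mathbb E\langle z,X_L\rangle^2=\frac{1-s^{2L}}m+s^{2L}\,\mathbb E\langle z,w\rangle^2\ge\frac12\mathbb E\langle z,w\rangle^2 .$$

Finally, $\eta^{-4}\le m^{10}$, so $\log\Gamma_L\le(L-1)(2\sqrt{Q\log2L}+10\log m)$. Combining these bounds gives

$$\mathbb E\langle z,w\rangle^2\le\frac{4\log\Gamma_L+4\log m+12}{m}\le\delta(L,Q,m).\qquad\square$$

### 5.2 Proof of Theorem 2.1

We hide the product $w$ in the leading eigenvector of a matrix built on a graph of large girth. Given signs $\xi_e\in\{\pm1\}$ on the edges, the *signed Laplacian* is the matrix of the quadratic form

$$\sum_{e=vv'}\big(f(v)-\xi_ef(v')\big)^2 .$$

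**Lemma 5.3.** *There are absolute constants $c_0,\nu_0>0$ such that the following holds for $\gamma\le1/3000$ and $\nu\ge\nu_0$. There is a graph $G$ with $N\le\nu/\sqrt\gamma$ vertices, edge signs $\xi_e$, and a vertex partition $V_A\cup V_B$, such that:*

1. *The girth of $G$ is at least $c_0\gamma^{-1/2}\log\nu$.*
2. *The Laplacian has a simple zero eigenvalue. Its other eigenvalues, and all eigenvalues of the signed Laplacian, lie in $[12\gamma,12]$.*
3. *Deleting the edges inside $V_A$ leaves components of diameter at most $4$. The same holds for $V_B$.*

Apply the lemma with $\nu=Z^{1/5}$, and put

$$m=\Big\lfloor\frac n{2N}\Big\rfloor,\qquad L=\Big\lfloor\frac{c_0\log\nu}{12\sqrt\gamma}\Big\rfloor .$$

For $Z_0$ large enough, we have $L\ge1$ and $m\ge n\sqrt\gamma/(4\nu)\ge3$. The girth of $G$ exceeds $8L+3$. For $c$ small enough, the hypothesis of the theorem implies $t<L\Delta$.

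*The hard distribution.* For a sign $\xi$, write $D(\xi)=\operatorname{diag}(1,\xi,\dots,\xi)\in O(m)$. Given matrices $g=(g_v)$ in $O(m)$, define a symmetric block matrix $M(g)$ by

$$M(g)_{vv}=\Big(1-\frac{\deg v}{12}\Big)I_m,\qquad M(g)_{vv'}=\frac1{12}\,g_vD(\xi_e)g_{v'}^*\quad\text{for each edge }e=vv' .$$

All other blocks are zero. Give the rows indexed by $V_A$ to $A$ and those indexed by $V_B$ to $B$. Pad with zero rows and columns until each site has $n/2$ rows.

Before padding, conjugation by $\operatorname{diag}(g_v)$ turns $12(I-M(g))$ into the direct sum of the Laplacian and $m-1$ copies of the signed Laplacian. Hence $M(g)\in\mathcal M(n,\gamma)$, and its leading eigenvector has blocks $u_v=N^{-1/2}g_ve_1$.

Let the $g_v$ be independent Haar matrices, and run the protocol on $M(g)$. Put $z_v=\hat u_v/\|\hat u_v\|$, with $z_v=e_1$ if $\hat u_v=0$. The Cauchy–Schwarz inequality gives

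$$\operatorname{ov}(\hat u,u)\le\frac1N\sum_v\langle z_v,g_ve_1\rangle^2 .$$

We can therefore fix a vertex $r$ such that

$$\mathbb E\operatorname{ov}(\hat u,u)\le\mathbb E\langle z_r,g_re_1\rangle^2.\tag{3}$$

*Layers around $r$.* Assign $U_1,\dots,U_L$ alternately to the two sites, so that the site that outputs $z_r$ does not hold $U_L$. Call an edge *private to $A$* if both ends lie in $V_A$, and similarly for $B$.

Set $S_{-1}=\{r\}$. For $0\le j<L$, let $S_j$ consist of the vertices reachable from $S_{j-1}$ without using an edge private to $O_{L-j}$. Let the height $h(v)$ be the least $j\ge0$ with $v\in S_j$, and let $h(v)=L$ if there is none.

An edge leaving $S_j$ is private to $O_{L-j}$. If $j<L-1$, it is consequently not private to $O_{L-j-1}$, so it ends in $S_{j+1}$. Thus every edge either joins vertices of equal height, or joins heights $j$ and $j+1$ and is private to $O_{L-j}$.

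By property 3, the set $S_{L-1}$ lies within distance $4L$ of $r$. The edges touching it lie in a ball of radius $4L+1$, so they form a forest. We can therefore choose vertex signs $\xi_v$ such that $\xi_e=\xi_v\xi_{v'}$ on each of these edges.

*The reduction.* Let $(R_v)$ be independent Haar matrices, independent of the $U_j$ and known to both sites. Set

$$F_v=U_{L-h(v)}\cdots U_1,\qquad g_v=R_vF_vD(\xi_v),$$

where $F_v=I$ when $h(v)=L$. Given the $U_j$, the $g_v$ are independent Haar matrices. So $M(g)$ has exactly the distribution used in (3).

Each site can construct its rows of $M(g)$ without communication. To see this, consider the three kinds of edges $e=vv'$:

- If $e$ does not touch $S_{L-1}$, then $F_v=F_{v'}=I$, and the block does not depend on the $U_j$.
- If $e$ touches $S_{L-1}$ and its ends have equal height, the block is $R_vR_{v'}^*/12$.
- If $h(v)=j$ and $h(v')=j+1$, the block is $R_vU_{L-j}R_{v'}^*/12$. This block and its transpose occur only in rows of $O_{L-j}$.

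Since $g_re_1=R_rw$, the sites can run the eigenvector protocol and output $z=R_r^*z_r$ as an estimate of $w$. For each fixed value of $(R_v)$, this is a protocol to which Theorem 5.1 applies.

Average over $(R_v)$, and use (3) together with $\log m\le\sqrt n\le\sqrt Q$. For absolute constants $C,C'$, we obtain

$$\mathbb E\operatorname{ov}(\hat u,u)\le\delta(L,Q,m)\le C\,\frac{L^2\nu\sqrt Q}{n\sqrt\gamma}\le C'\,\frac{\nu\log^2\nu}{\sqrt Z}.$$

The last expression is at most $Z^{-1/4}$ when $Z_0$ is large enough. The bound holds on average over $g$, and hence for some $M(g)$. $\square$

## 6 Proof of technical Lemmas

### 6.1 Proof of Remark 2.2

Choose a shared vector $y_0$ with independent entries, uniform on the multiples of $n^{-3}$ in $[-1,1]$. Some coordinate of $u$ has magnitude at least $n^{-1/2}$. Conditioning on the other entries of $y_0$ shows that $|\langle y_0,u\rangle|\ge n^{-4}$ with probability at least $1-n^{-3}$.

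Put $M'=M/(1-\gamma)$, and iterate

$$y_1=M'y_0,\qquad y_{k+1}=2M'y_k-y_{k-1}.$$

Then $y_k=T_k(M')y_0$, where $T_k$ is the Chebyshev polynomial. Each step requires one exchange of half-vectors, which takes $\Delta$ rounds.

Stop at the first $d$ for which $T_d(1/(1-\gamma))\ge n^6$. Then $d=O(\gamma^{-1/2}\log n)$ and $T_d(1/(1-\gamma))\le4n^6$. On the event above, the component of $y_d$ along $u$ has norm at least $n^2$, while its orthogonal component has norm at most $\sqrt n$.

A rounding error is propagated by a Chebyshev polynomial of the second kind in $M'$, of norm at most $4(d+1)n^6$. Hence $O(\log n)$ bits per entry suffice. $\square$

### 6.2 Proof of Lemma 5.2

For a vector $\Phi$, let $\Phi^{\mathcal R}=\operatorname{Tr}_{\mathcal S}\Phi\Phi^*$ denote its marginal on $\mathcal R$. We use the following elementary fact:

$$\Phi^{\mathcal R}\preceq\Gamma\,\Theta^{\mathcal R}\quad\Longrightarrow\quad\Phi=K'\Theta\ \text{ for some $K'$ acting on $\mathcal S$ with }\|K'\|^2\le\Gamma.\tag{4}$$

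Indeed, for each vector $v$ on $\mathcal R$, let $K'$ send $(v^*\otimes I)\Theta$ to $(v^*\otimes I)\Phi$. The hypothesis says that this map is well defined and has norm at most $\sqrt\Gamma$. Extend it by zero on the orthogonal complement.

**Lemma 6.1 (Smoothing, cf. [6]).** *Let $\alpha,\beta\succeq0$ be operators of finite rank on $\mathcal R$. There is a contraction $C$ on $\mathcal R$ with $C(\alpha+\beta)C^*=\alpha$, such that*

$$\|(I-C)\Phi\|^2\le\operatorname{Tr}\beta\qquad\text{whenever }\Phi^{\mathcal R}\preceq\alpha+\beta .$$

*Proof.* Take $C=\alpha^{1/2}(\alpha+\beta)^{-1/2}$, with the inverse taken on the support. Then $C^*C\preceq I$ and $C(\alpha+\beta)^{1/2}=\alpha^{1/2}$. Consequently,

$$\|(I-C)\Phi\|^2\le\|(\alpha+\beta)^{1/2}-\alpha^{1/2}\|_F^2=\operatorname{Tr}(2\alpha+\beta)-2\operatorname{Tr}\big[\alpha^{1/2}(\alpha+\beta)^{1/2}\big].$$

This is at most $\operatorname{Tr}\beta$, because $(\alpha+\beta)^{1/2}\succeq\alpha^{1/2}$. $\square$

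The next lemma bounds what a state carrying $Q$ qubits about $U$ reveals about a random pair $(x,Ux)$. We write $X_+$ for the positive part of a Hermitian operator $X$.

**Lemma 6.2.** *Let $\rho(U)$, $U\in O(m)$, be density operators on a finite-dimensional space. Suppose that $\rho(U)\preceq4^Q\sigma$ for a fixed $\sigma\succeq0$ with $\operatorname{Tr}\sigma\le1$. For Haar $U$, put*

$$\bar\rho=\mathbb E_U\rho(U),\qquad\rho_{xy}=\mathbb E_U\big[p_s(Ux,y)\rho(U)\big].$$

*Then, for independent uniform $x,y$ and every $\mu>0$,*

$$\mathbb E_{x,y}\operatorname{Tr}(\rho_{xy}-\mu\bar\rho)_+\le H/\mu .$$

*Proof.* Almost every $\rho(U)$ is supported in the support of $\bar\rho$, so we restrict to that space. Define

$$\mathcal D(x,y)=\operatorname{Tr}\big[\rho_{xy}\bar\rho^{-1/2}\rho_{xy}\bar\rho^{-1/2}\big].$$

Let $\Pi$ project onto the positive eigenspace of $\rho_{xy}-\mu\bar\rho$. Put $a=\operatorname{Tr}\Pi\rho_{xy}$ and $b=\operatorname{Tr}\Pi\bar\rho$, so that $a\ge\mu b$. By the Cauchy–Schwarz inequality,

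$$a^2\le\|\bar\rho^{1/4}\Pi\bar\rho^{1/4}\|_F^2\;\|\bar\rho^{-1/4}\rho_{xy}\bar\rho^{-1/4}\|_F^2\le b\,\mathcal D(x,y).$$

Hence $\operatorname{Tr}(\rho_{xy}-\mu\bar\rho)_+\le a\le\mathcal D(x,y)/\mu$. It remains to show that $\mathbb E\mathcal D\le H$.

Let $U,V$ be independent Haar matrices, let $\tau=s^2$, and set

$$\pi(U,V)=\operatorname{Tr}\big[\rho(U)\bar\rho^{-1/2}\rho(V)\bar\rho^{-1/2}\big],\qquad\varphi(W)=\mathbb E_x\,p_\tau(Wx,x).$$

Integrating first over $y$ and then over $x$ gives

$$\mathbb E\mathcal D=\mathbb E_{U,V}\big[\pi(U,V)\,\varphi(V^*U)\big].\tag{5}$$

We bound the moments of $\varphi$ by invariant theory. The expansion of the Poisson kernel gives $\varphi(W)=\sum_i\tau^i\chi_i(W)$, where $\chi_i$ is the character of $O(m)$ on harmonics of degree $i$. The characters on all homogeneous polynomials have generating function $\det(I-\tau W)^{-1}$. Each homogeneous polynomial is uniquely a harmonic plus $\|x\|^2$ times a homogeneous polynomial of degree two less. Therefore

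$$\varphi(W)=\frac{1-\tau^2}{\det(I-\tau W)}.$$

Let $k\ge1$ be an integer. The Haar average of a character is the dimension of the invariant subspace. So the coefficient of $\tau^i$ in $\mathbb E_W\det(I-\tau W)^{-k}$ is the dimension of the $O(m)$-invariant homogeneous polynomials of degree $i$ in $k$ vectors.

By the first fundamental theorem for the orthogonal group [26], these invariants are generated by the $k(k+1)/2$ inner products of the vectors. Each generator has degree two, so

$$\mathbb E_W\det(I-\tau W)^{-k}\le(1-\tau^2)^{-k(k+1)/2}.$$

Since $1-\tau^2\ge1/(2L)$, we conclude that

$$\big(\mathbb E\varphi^k\big)^{1/k}\le(1-\tau^2)^{-(k-1)/2}\le(2L)^{(k-1)/2}.\tag{6}$$

For fixed $V$, the function $\pi(\cdot,V)$ is a probability density. It is nonnegative as the trace of a product of two positive operators, and its mean is $\operatorname{Tr}\rho(V)=1$. It is also bounded by $4^Q\zeta(V)$, where

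$$\zeta(V)=\operatorname{Tr}\big[\sigma\bar\rho^{-1/2}\rho(V)\bar\rho^{-1/2}\big],\qquad\mathbb E_V\zeta(V)\le1 .$$

Jensen's inequality and (6) now give

$$\mathbb E_U\big[\pi(U,V)\varphi(V^*U)\big]\le\Big(\mathbb E_U\big[\pi(U,V)\varphi(V^*U)^k\big]\Big)^{1/k}\le\big(4^Q\zeta(V)\big)^{1/k}(2L)^{(k-1)/2}.$$

Averaging over $V$ in (5) yields $\mathbb E\mathcal D\le4^{Q/k}(2L)^{(k-1)/2}$. For $k=\lceil\sqrt{Q/\log2L}\,\rceil$, this is at most $H$. $\square$

**Proof of Lemma 5.2.** Fix $x_1,\dots,x_{j-1}$ for the construction, and abbreviate $x=x_j$, $y=x_{j+1}$ and $U=U_{j+1}$. Evaluating $\Psi_{j-1}$ at a value of $U$ gives a unit vector. Let $\rho(U)$ be its marginal on $\mathcal R$. This operator depends on neither $x$ nor $y$.

We first check the hypotheses of Lemma 6.2. Expand every unitary of $O_{j+1}$ in its finitely many matrix entries. This writes $\psi$ as a finite linear combination of functions of the other site's inputs, with coefficients depending on the inputs of $O_{j+1}$. Hence all the $\rho(U)$ are supported in one finite-dimensional space.

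At time zero, $\rho(U)$ does not depend on $U$. Operations on $\mathcal S$ leave it unchanged. Operations on $\mathcal R$, and transfers from $\mathcal R$ to $\mathcal S$, act on it by positive trace-preserving maps that do not depend on $U$.

When $O_{j+1}$ emits $q$ qubits, the new marginal $\rho'$ and the old marginal $\rho$ satisfy

$$\rho'\preceq4^q\,\rho\otimes(I/2^q).$$

Indeed, $\rho\otimes(I/2^q)$ is the average of the $4^q$ conjugates of $\rho'$ by Pauli operators on the message, and $\rho'$ is one of them. By induction, $\rho(U)\preceq4^Q\sigma$ for a state $\sigma$ that does not depend on $U$.

Thus Lemma 6.2 applies. In its notation,

$$\Psi_{j-1}^{\mathcal R}=\bar\rho,\qquad(N_{j+1}\Psi_{j-1})^{\mathcal R}=\rho_{xy}.$$

*First smoothing.* Let $K$ witness the confinement of pointer $j$, and put $\mu=\Gamma H/\eta^2$. Apply Lemma 6.1 with $\alpha=\mu\bar\rho$ and $\beta=(\rho_{xy}-\mu\bar\rho)_+$. Together with Lemma 6.2, this gives a contraction $C_1$ on $\mathcal R$ with

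$$C_1\rho_{xy}C_1^*\preceq\mu\bar\rho,\qquad\|(I-C_1)N_{j+1}\Psi_{j-1}\|_{\rm av}^2\le H/\mu .$$

Set $\Phi=KC_1N_{j+1}\Psi_{j-1}$. Since $K$ acts on $\mathcal R$ and $N_{j+1}$ acts on $\mathcal S$,

$$\Psi_{j+1}-\Phi=N_{j+1}(\Psi_j-K\Psi_{j-1})+K(I-C_1)N_{j+1}\Psi_{j-1}.$$

The vector $\Psi_j-K\Psi_{j-1}$ does not depend on $y$. Using (2) for the first term, we obtain

$$\|\Psi_{j+1}-\Phi\|_{\rm av}\le\varepsilon+\sqrt{\Gamma H/\mu}=\varepsilon+\eta.\tag{7}$$

Moreover, $\Phi^{\mathcal R}\preceq\mu\theta$, where $\theta=K\bar\rho K^*$. The operator $\theta$ does not depend on $y$. Although $K$ may have a large norm, the trace of $\theta$ is small on average:

$$\mathbb E\operatorname{Tr}\theta=\|K\Psi_{j-1}\|_{\rm av}^2\le(1+\varepsilon)^2\le4.\tag{8}$$

This estimate avoids a second factor of $\Gamma$ in the conclusion.

*Second smoothing.* Apply Lemma 6.1 with $\alpha=\Psi_j^{\mathcal R}$ and $\beta=\eta^2\theta$. The resulting contraction $C_2$ does not depend on $y$, and

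$$(C_2\Phi)^{\mathcal R}\preceq\mu\,C_2\theta C_2^*\preceq\mu\eta^{-2}\,\Psi_j^{\mathcal R}.$$

By (4), we have $C_2\Phi=K'\Psi_j$ for an operator $K'$ on $\mathcal S$ with $\|K'\|^2\le\Gamma H\eta^{-4}$. By (2), Lemma 6.1 and (8),

$$\|(I-C_2)\Psi_{j+1}\|_{\rm av}=\|(I-C_2)\Psi_j\|_{\rm av}\le2\eta .$$

Combining this with (7) gives

$$\|\Psi_{j+1}-K'\Psi_j\|_{\rm av}\le\|(I-C_2)\Psi_{j+1}\|_{\rm av}+\|C_2(\Psi_{j+1}-\Phi)\|_{\rm av}\le\varepsilon+3\eta .$$

All the operators were constructed explicitly and are measurable functions of the pointers. $\square$

### 6.3 Proof of Lemma 5.3

We use two published results.

- For every prime $q\equiv1\pmod4$ with $q\ge13$, there is a connected $6$-regular graph on at most $q^3$ vertices, with girth at least $2\log_5q$ and second adjacency eigenvalue at most $2\sqrt5$ (Lubotzky, Phillips and Sarnak [17]).
- Every $6$-regular graph has edge signs for which all eigenvalues of the signed adjacency matrix are at most $2\sqrt5$ (Marcus, Spielman and Srivastava [18]).

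For $\nu$ large, choose such a prime in $[\nu^{1/3}/2,\nu^{1/3}]$, and let $G_0$ be the corresponding signed graph. The nonzero eigenvalues of its Laplacian, and all eigenvalues of its signed Laplacian, are at least $6-2\sqrt5>3/2$.

Let $\ell$ be the largest integer congruent to $1$ modulo $4$ with $120\ell^2\le1/\gamma$. Then $\ell\ge5$ and $\ell\ge(480\gamma)^{-1/2}$. Orient the edges of $G_0$ arbitrarily, and replace each one by a path of $\ell$ edges. Put the original sign on the last edge of the path and $+1$ on the others.

The resulting graph $G$ has at most $3\ell\nu\le\nu/\sqrt\gamma$ vertices. Its girth is $\ell$ times that of $G_0$, which proves property 1.

Put the original vertices in $V_A$. Label the interior vertices of each path by repeating the pattern $A,B,B,A$. Deleting the edges inside $V_A$ leaves isolated vertices and paths of three edges. Deleting the edges inside $V_B$ leaves paths of three edges and trees of radius two centered at the original vertices. This proves property 3.

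For property 2, let $\mathcal E(f)$ be either the signed or the unsigned Laplacian form of $G$. Let $\mathcal E_e(f)$ be the contribution of the path replacing $e$. In the unsigned case, assume that $f$ sums to zero over the original vertices. The Cauchy–Schwarz inequality along each path and the spectral bound for $G_0$ give

$$\frac32\sum_{v\in G_0}f(v)^2\le\ell\,\mathcal E(f).$$

If $v'$ is an interior vertex of the path $e$ starting at $v$, then $f(v')^2\le2f(v)^2+2\ell\,\mathcal E_e(f)$. Each original vertex starts at most six paths, so

$$\sum_{v\in G}f(v)^2\le12\ell\sum_{v\in G_0}f(v)^2+2\ell^2\mathcal E(f)\le10\ell^2\mathcal E(f).$$

By the Courant–Fischer theorem, the eigenvalues in question are at least $1/(10\ell^2)\ge12\gamma$. They are at most $12$ because the maximum degree is $6$. $\square$

## 7 Matrix Function Estimation

Eigenvector computation is closely related to applying a function of $M$ to a given vector. For this second problem, Theorem 5.1 identifies the optimal error, including its constant.

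Let $\Lambda\subseteq[-1,1]$ be a compact interval, and let $f:\Lambda\to\mathbb R$ be continuous. The sites hold symmetric $n\times n$ matrices $M_A$ and $M_B$, each of norm at most one. The spectrum of $M=M_A+M_B$ lies in $\Lambda$. Both sites know a unit vector $b$, and $A$ must output an estimate $\hat y$ of $f(M)b$. Write

$$E_d(f)=\min_{\deg P\le d}\ \max_{\lambda\in\Lambda}|f(\lambda)-P(\lambda)| .$$

**Theorem 7.1.** *Consider a $(t,Q)$-protocol. Put $d=\lfloor t/\Delta\rfloor$ and $m=\lfloor n/(d+2)\rfloor$, and assume $m\ge3$. There is an instance on which*

$$\mathbb E\|\hat y-f(M)b\|^2\ge\big(1-\delta(d+1,Q,m)\big)\,E_d(f)^2 .$$

*If $\Lambda\subset(0,1]$, the instance can be chosen with $M_A,M_B\succeq0$.*

Conversely, $d$ exchanges of rounded vectors give both sites $Mb,\dots,M^db$. For fixed $d$ and $f$, this achieves error $E_d(f)+1/n$ with $O(n\log n)$ bits. For every budget between this amount and $o(n^2)$, the optimal worst-case root mean square error therefore converges to $E_d(f)$ as $n\to\infty$.

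For linear systems, take $\Lambda=[1/\kappa,1]$ with $\kappa\ge2$, and $f(\lambda)=1/\lambda$. Chebyshev's formula [19] reads

$$E_d(f)=\frac{\kappa-1}2\left(\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\right)^d.\tag{9}$$

**Corollary 7.2.** *Let $0<\epsilon<1/8$ and $d_*=\frac12(\sqrt\kappa-1)\log\frac1{8\epsilon}$. Suppose that $n\le Q\le c_1n^2/(d_*+2)^5$, where $c_1>0$ is a small absolute constant. If a $(t,Q)$-protocol satisfies*

$$\mathbb E\|\hat y-M^{-1}b\|^2\le\epsilon^2\|M^{-1}b\|^2$$

*on all instances with $M_A,M_B\succeq0$, then $t\ge\Delta d_*$.*

*Proof.* Otherwise $d<d_*$, and the condition on $Q$ gives $m\ge3$ and $\delta(d+1,Q,m)\le3/4$. Since $\|M^{-1}b\|\le\kappa$, Theorem 7.1 and (9) imply

$$\epsilon\ge\frac{E_d(f)}{2\kappa}\ge\frac18\exp\Big(-\frac{2d}{\sqrt\kappa-1}\Big)>\epsilon ,$$

a contradiction. $\square$

Thus the rate $\Delta\sqrt\kappa\log(1/\epsilon)$, familiar from span-restricted optimization [1, 23], is necessary for arbitrary quantum protocols within this budget.

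### 7.1 Proof of Theorem 7.1

Assume $E_d(f)>0$, put $L=d+1$, and let $P$ be a best approximation of degree at most $d$. By the alternation theorem [19], there are points $\lambda_0<\dots<\lambda_L$ in $\Lambda$ at which $f-P$ takes the values $\pm E_d(f)$ with alternating signs.

Give $\lambda_i$ a probability weight proportional to $\prod_{k\ne i}|\lambda_i-\lambda_k|^{-1}$. Let $q_0=1,q_1,\dots,q_L$ be the orthonormal polynomials of this measure. The divided difference of order $L$ annihilates polynomials of degree at most $d$. Hence the function $\lambda_i\mapsto(-1)^i$ is orthogonal to them, and it equals $\pm q_L$.

Let $J$ be the matrix of multiplication by $\lambda$ in the basis $q_0,\dots,q_L$. It is tridiagonal, its spectrum lies in $\Lambda$, and

$$f(J)_{L0}=\langle q_L,f\rangle=\langle q_L,f-P\rangle=\pm E_d(f).$$

Assign Haar matrices $U_1,\dots,U_L$ alternately to the sites, with $O_L=B$. We split $J=J_A+J_B$ so that the entries $(j-1,j)$ and $(j,j-1)$ occur only in the summand of $O_j$.

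In general, let $J_B$ consist of the off-diagonal entries assigned to $B$. These entries lie in disjoint $2\times2$ blocks, so $\|J_B\|\le1$. The remainder $J_A$ is a direct sum of principal submatrices of $J$, so $\|J_A\|\le1$.

If $\Lambda\subset(0,1]$, use instead the Cholesky decomposition $J=\sum_{j=0}^Lc_jc_j^*$, in which $c_j$ is supported on $\{j,j+1\}$. Give the term $c_{j-1}c_{j-1}^*$ to $O_j$ for $1\le j\le L$, and the last term to $A$. Then $0\preceq J_A,J_B\preceq J$.

Put $F_0=I$ and $F_j=U_j\cdots U_1$. Let $M_A$ have blocks $(J_A)_{ij}F_iF_j^*$, and define $M_B$ in the same way. Each site can construct its own matrix, because $F_jF_{j-1}^*=U_j$. On any unused coordinates, set $M_A=\lambda_0I$ and $M_B=0$.

Let $b$ equal $e_1$ in block $0$ and vanish elsewhere. On the used coordinates, $M$ is conjugate to $J\otimes I_m$ by $\operatorname{diag}(F_j)$. Block $L$ of $f(M)b$ is therefore $\pm E_d(f)\,w$.

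Let $z$ be a unit vector whose span contains block $L$ of $\hat y$. The distance from $\pm E_d(f)w$ to this span gives

$$\|\hat y-f(M)b\|^2\ge E_d(f)^2\big(1-\langle z,w\rangle^2\big).$$

Since $t<L\Delta$, Theorem 5.1 yields the claimed bound on average over the $U_j$, and hence on some instance. $\square$

## References

[1] Y. Arjevani and O. Shamir. Communication complexity of distributed convex learning and optimization. *NeurIPS*, 2015.

[2] B. Augustino, S. Chakrabarti, E. Fontana, D. Herman, J. L. Kim, G. Ozgul, and N. Voronova. Near-optimal quantum lower bounds for convex optimization via Fourier rank. arXiv:2609.09035, 2026.

[3] S. Axler, P. Bourdon, and W. Ramey. *Harmonic Function Theory*. Springer, second edition, 2001.

[4] K. Ball. An elementary introduction to modern convex geometry. In *Flavors of Geometry*, Cambridge University Press, 1997.

[5] A. M. Childs. Quantum lower bounds for convex optimization and real matrix-vector query problems. arXiv:2609.05679, 2026.

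[6] N. Datta and R. Renner. Smooth entropies and the quantum information spectrum. *IEEE Trans. Inform. Theory*, 55, 2009.

[7] M. Dereziński, E. N. Epperly, and R. A. Meyer. The matrix-vector complexity of $Ax=b$. arXiv:2602.04842, 2026.

[8] M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. Woodruff, and G. Ye. Improving the bit complexity of communication for distributed convex optimization. arXiv:2403.19146, 2024.

[9] D. Gilboa, H. Michaeli, D. Soudry, and J. R. McClean. Exponential quantum communication advantage in distributed inference and learning. arXiv:2310.07136, 2023.

[10] R. Jain, J. Radhakrishnan, and P. Sen. The quantum communication complexity of the pointer chasing problem: the bit version. *FSTTCS*, 2002.

[11] D. Kempe and F. McSherry. A decentralized algorithm for spectral analysis. *J. Comput. System Sci.*, 74, 2008.

[12] B. Klartag and O. Regev. Quantum one-way communication can be exponentially stronger than classical communication. *STOC*, 2011.

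[13] H. Klauck, A. Nayak, A. Ta-Shma, and D. Zuckerman. Interaction in quantum communication. *IEEE Trans. Inform. Theory*, 53, 2007.

[14] S. B. Korada, A. Montanari, and S. Oh. Gossip PCA. *SIGMETRICS*, 2011. arXiv:1103.4195.

[15] J. Kuczyński and H. Woźniakowski. Estimating the largest eigenvalue by the power and Lanczos algorithms with a random start. *SIAM J. Matrix Anal. Appl.*, 13, 1992.

[16] N. Linial. Locality in distributed graph algorithms. *SIAM J. Comput.*, 21, 1992.

[17] A. Lubotzky, R. Phillips, and P. Sarnak. Ramanujan graphs. *Combinatorica*, 8, 1988.

[18] A. Marcus, D. Spielman, and N. Srivastava. Interlacing families I: Bipartite Ramanujan graphs of all degrees. *Ann. of Math.*, 182, 2015.

[19] G. Meinardus. *Approximation of Functions: Theory and Numerical Methods*. Springer, 1967.

[20] A. Montanaro and C. Shao. Quantum communication complexity of linear regression. arXiv:2210.01601, 2022.

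[21] A. Montanaro and C. Shao. Quantum and classical query complexities of functions of matrices. arXiv:2311.06999, 2023.

[22] N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM J. Comput.*, 22, 1993.

[23] K. Scaman, F. Bach, S. Bubeck, Y. T. Lee, and L. Massoulié. Optimal algorithms for smooth and strongly convex distributed optimization in networks. *ICML*, 2017.

[24] M. Simchowitz, A. El Alaoui, and B. Recht. Tight query complexity lower bounds for PCA via finite sample deformed Wigner law. *STOC*, 2018.

[25] A. Singer and H.-T. Wu. Vector diffusion maps and the connection Laplacian. *Comm. Pure Appl. Math.*, 65, 2012.

[26] H. Weyl. *The Classical Groups*. Princeton University Press, 1939.
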